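\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\PG}{\mathrm{PG}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Smaller complete arcs in projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every projective plane of order $q$ contains a complete arc with at most
\[ (1+o(1))\sqrt{3q\log q} \]
points, as $q\to\infty$. This replaces the large power of $\log q$ in the 2003 bound of Kim and Vu by a square root, and confirms the asymptotic form of a bound conjectured on the basis of greedy algorithms.
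\end{abstract}

\maketitle

\section{Introduction}

An \emph{arc} in a finite projective plane is a set of points no three of which are collinear. It is \emph{complete} if no larger arc contains it, or equivalently if every other point lies on a line through two of its points. How small can a complete arc be? The question goes back to the work of Segre~\cite{Segre} in the 1950s. We write $t(\Pi)$ for the least size of a complete arc in a plane $\Pi$.

If $\Pi$ has order $q$, then counting the points on the lines spanned by an arc shows that $t(\Pi)\ge(1-o(1))\sqrt{2q}$, a bound of Lunelli and Sce~\cite{LS}. Upper bounds have been harder to obtain. The early ones were algebraic and applied only to the Galois planes $\PG(2,q)$, where Sz\H{o}nyi~\cite{Szonyi} reached $O(q^{3/4})$. In 2003, Kim and Vu~\cite{KV} combined the R\"odl nibble with a new concentration inequality for polynomials to prove that $t(\Pi)\le\sqrt q\,(\log q)^{c}$ in every plane. Their proof takes $c=300$, and they indicate that $c$ can be lowered to $10$. To our knowledge this has remained the best bound valid for all large $q$, even in $\PG(2,q)$.

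A much smaller bound has long been expected. Experiments of Fisher, reported in~\cite{KV}, suggest that a typical complete arc has about $\sqrt{3q\log q}$ points. Bartoli, Davydov, Faina, Kreshchuk, Marcugini and Pambianco~\cite{BDFKMP} conjectured an upper bound on $t(\PG(2,q))$ with this leading term, derived it from an unproved hypothesis about a greedy algorithm, and supported it with extensive computation. We prove that this leading term is an upper bound in every plane.

\begin{theorem}\label{thm:main}
If $\Pi$ is a projective plane of order $q$, then
\[ t(\Pi)\le(1+o(1))\sqrt{3q\log q}\,, \]
as $q\to\infty$.
\end{theorem}

The same bound was obtained by Nagy~\cite{Nagy} for \emph{saturating sets}, which must span lines covering the plane but may contain collinear triples. Theorem~\ref{thm:main} shows that it survives the requirement that the set be an arc. In the language of coding theory, the theorem gives $q$-ary MDS codes of redundancy $3$, covering radius $2$ and length at most $(1+o(1))\sqrt{3q\log q}$.

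A factor of order $\sqrt{\log q}$ still separates the upper and lower bounds. We do not decide whether $t(\Pi)=O(\sqrt q)$, and we do not obtain the lower-order terms conjectured in~\cite{BDFKMP}.

\subsection{Arcs of higher degree, and caps}
The proof applies to two standard generalisations. An \emph{$m$-arc} is a set with at most $m$ points on each line, and a \emph{cap} is a set in $\PG(N,q)$ with at most two points on each line. In both cases \emph{complete} means maximal under inclusion.

For $m\ge3$ it is already a classical problem to find complete $m$-arcs with fewer than $q$ points. Bartoli, Giulietti and Zini~\cite{BGZ} did so for $m=3$, and Bartoli and Micheli~\cite{BM} for $m\ge8$, using algebraic curves in suitable Galois planes. We know of no earlier bound of the form $q^{1-c}$ that holds for all large $q$. For caps, the method of Kim and Vu gives $O(q^{(N-1)/2}(\log q)^{300})$~\cite{BFMP}, and the bound below was conjectured in~\cite{BDFMP}. For special $N$ or $q$, algebraic constructions avoid the logarithm altogether; see for example~\cite{CCMP}.

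\begin{theorem}\label{thm:further}
Fix $m\ge2$ and $N\ge2$, and let $q\to\infty$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every projective plane of order $q$ contains a complete $m$-arc of size at most
\[ (1+o(1))\big((m+1)(m-1)!\,q^{m-1}\log q\big)^{1/m}. \]
\item $\PG(N,q)$ contains a complete cap of size at most $(1+o(1))\sqrt{(N+1)q^{N-1}\log q}$.
\end{enumerate}
\end{theorem}

We make no claim that the exponent $1-1/m$ in (a) is optimal when $m\ge3$.

\subsection{Greedy arcs}
The constant $\sqrt3$ has a simple heuristic explanation. Grow an arc by repeatedly adding a random point that lies on none of the lines spanned so far. After $s$ steps one expects about $q^2e^{-s^2/2q}$ such points to be left. When $s$ is close to $\sqrt{3q\log q}$ this number becomes $o(s)$, and the arc can then be completed arbitrarily.

There are two obstacles to making this rigorous. The first is that errors feed on themselves. If some points are eliminated a little too slowly, then the points that compete with them are eliminated too quickly, and the obvious bounds on this effect grow exponentially. The second is that the process must be followed until each surviving point competes with only $o(\log q)$ others. A union bound over the whole plane fails well before then. We overcome the first obstacle by changing the probabilities with which points are chosen, so our results say nothing about the uniform greedy algorithm itself.

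\subsection{Methods and related work}
We use very little geometry. A \emph{linear space} is a finite set of points with a family of subsets, called lines, such that each line has at least two points and any two points lie on exactly one line. We define $m$-arcs and completeness as above. The \emph{$m$-degree} of a point $x$ is the number of collinear $(m+1)$-sets containing it, that is, $\sum_{\ell\ni x}\binom{|\ell|-1}{m}$. Both theorems above follow from the next one.

\begin{theorem}\label{thm:general}
Fix $m\ge2$. Consider a linear space with $n\le D^{\log D}$ points in which every point has $m$-degree $(1\pm(\log D)^{-3})D$ and every line has at most $D^{1/m}(\log D)^{-19}$ points. Then the space contains a complete $m$-arc of size at most
\[ (1+o(1))\,n\Big(\frac{\log D}{mD}\Big)^{1/m}, \]
where $o(1)\to0$ as $D\to\infty$.
\end{theorem}

In this generality the constant cannot be improved for $m=2$, as we show in the appendix.

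\begin{proposition}\label{prop:sharp}
For every $\eps\in(0,1)$ there are linear spaces satisfying the hypotheses of Theorem~\ref{thm:general}, with $m=2$ and $D$ arbitrarily large, in which every complete arc has at least $(1-\eps)n\sqrt{(\log D)/(2D)}$ points.
\end{proposition}

The main idea of the proof comes from the work of Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS} on sphere packing. They construct large independent sets by a nibble in graphs whose codegrees are only polylogarithmically smaller than their degrees. Their observation is that such a codegree bound reproduces itself. The variance of the number of survivors in a set is a sum of codegrees, and since vertices are only removed, a one-sided martingale inequality gives a strong upper tail even if a single step can destroy the whole set. No control of triple intersections is needed. They delete the few vertices that violate the bounds, and they restore regularity after every step so that errors do not compound.

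We use the same variance estimate (Lemma~\ref{lem:variance}) and the same deletions. Because this argument is content with a very weak codegree bound, it continues to work in the sparse final stage described above. Their regularisation, however, adds artificial edges, and that would remove points without putting them on a line spanned by the arc. We instead give each point a weight that grows at exactly the rate at which the point is at risk of elimination, and we choose points in proportion to their weights. Martingale weights of this kind go back to Johansson~\cite{Johansson} and Kahn~\cite{Kahn}, and were used for independent sets by Martinsson and Steiner~\cite{MS}.

Bennett and Bohman~\cite{BB} analysed the uniform greedy algorithm in hypergraphs with small codegrees. Their result gives \emph{lower} bounds of the order appearing in Theorem~\ref{thm:general}, and our statistics $e_j$ are weighted versions of the degrees that they track. Other recent work on large independent sets and colourings in sparse structures includes~\cite{BDMW,DLMVY,YZ}. Small \emph{maximal} independent sets were constructed by a nibble in regular graphs of girth five by Harutyunyan, Horn and Verstra\"ete~\cite{HHV}.

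\subsection{Notation}
Logarithms are natural, and $a=b\pm c$ means $|a-b|\le c$. The integer $m\ge2$ is fixed, and implicit constants may depend on it. We write $V$ for the point set of a linear space and $\ell_{xy}$ for the line through distinct points $x$ and $y$. For $w:V\to[0,\infty)$ and $X\subseteq V$ we put $w(X)=\sum_{x\in X}w(x)$ and $\pi(X)=\prod_{x\in X}w(x)$.

A point is \emph{covered} by an $m$-arc $S$ if it belongs to $S$ or lies on a line containing $m$ points of $S$. Every $m$-arc can be extended to a complete one, and the extension uses only uncovered points.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:further}}

We first check that projective planes and spaces satisfy the hypotheses of Theorem~\ref{thm:general}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:further}]
A plane of order $q$ has $n=q^2+q+1$ points, each of $m$-degree
\[ D=(q+1)\binom qm=(1+o(1))\frac{q^{m+1}}{m!}\,. \]
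Its lines have $q+1=O(D^{1/(m+1)})$ points, so Theorem~\ref{thm:general} applies when $q$ is large. It gives a complete $m$-arc of size at most
\[ (1+o(1))\,q^2\Big(\frac{(m+1)\,m!\log q}{m\,q^{m+1}}\Big)^{1/m}. \]
This is Theorem~\ref{thm:further}(a), and the case $m=2$ is Theorem~\ref{thm:main}.

The space $\PG(N,q)$ has $n=(1+o(1))q^N$ points, each of $2$-degree $D=(n-1)(q-1)/2$. Its lines have $q+1=O(D^{1/3})$ points. Theorem~\ref{thm:general} with $m=2$ gives a complete cap of size at most $(1+o(1))q^N\sqrt{(N+1)q^{-N-1}\log q}$, which is Theorem~\ref{thm:further}(b).
\end{proof}

\section{Tracking lines, codegrees and degrees}\label{sec:process}

In this section we define a random process that grows an $m$-arc, and show that each of its local statistics is unlikely to misbehave.

A \emph{state} is a pair $(S,w)$, where $S$ is an $m$-arc and $w:V\to[0,\infty)$ vanishes on all points covered by $S$. Points of positive weight are \emph{live}. For a live point $x$, let $N(x)$ consist of $x$ and all live points $y\ne x$ for which $\ell_{xy}$ contains $m-1$ points of $S$. Thus $N(x)$ is exactly the set of live points that become covered if $x$ is added to $S$, and $y\in N(x)$ if and only if $x\in N(y)$. The \emph{degree} and \emph{codegree} are
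\[ d(x)=w(N(x))\qquad\text{and}\qquad c(x,x')=w(N(x)\cap N(x'))\,. \]
For $1\le j\le m$, let $\cE_j(x)$ be the family of $j$-sets $U$ of live points other than $x$ such that $U\cup\{x\}$ lies on a line containing exactly $m-j$ points of $S$. We put
\[ e_j(x)=\sum_{U\in\cE_j(x)}\pi(U)\,, \]
and we let $\cE_{m+1}(x)=\emptyset$ and $e_{m+1}(x)=0$. Note that $d(x)=w(x)+e_1(x)$.

The process has positive parameters $\eta,h,\tau$, which we assume satisfy
\begin{equation}\label{eq:params}
h\ge1\qquad\text{and}\qquad 1\le h\tau\le\frac1{100m\eta}\,.
\end{equation}
In particular $\eta\le1/(100m)$. A live point $x$ is \emph{within limits} if
\begin{equation}\label{eq:limits}
w(x)<\eta^8,\qquad w(\ell)<\eta^6,\qquad c(x,x')<\eta^4,\qquad d(x)<h,\qquad e_j(x)<h
\end{equation}
for all lines $\ell\ni x$, all live $x'\ne x$ and all $j$. We start from a state in which every live point is within limits, and we run for continuous time $\tau$ under three rules.
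\begin{itemize}[leftmargin=2em]
\item \emph{Selection.} Each live point $y$ is selected at rate $w(y)$. When this happens, $y$ is added to $S$ and the weights on $N(y)$ are set to zero.
\item \emph{Growth.} Between events, each live weight obeys $\dot w(x)=d(x)w(x)$.
\item \emph{Discarding.} Whenever some live points fail to be within limits, their weights are at once set to zero.
\end{itemize}
Discarding cannot increase any quantity in~\eqref{eq:limits}, so the remaining live points are within limits afterwards. Each selection or discard removes a live point, and the weights stay bounded. Hence the process is well defined, and $(S,w)$ is always a state.

We indicate time by a subscript. A value at time $t$ is measured \emph{before} any discards made at time $t$, so it is the value that is tested against~\eqref{eq:limits}. If $x$ is live at time $t$, then
\begin{equation}\label{eq:weight}
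w_t(x)=w_0(x)\exp\Big(\int_0^td_s(x)\,ds\Big).
\end{equation}
The goal of this section is the following lemma.

\begin{lemma}\label{lem:track}
Assume~\eqref{eq:params}, and suppose that initially $w(\ell)\le\eta^6/2$ for all lines $\ell$ and $c(x,x')\le\eta^4/4$ for all distinct live $x,x'$. Then for all $t\le\tau$,
\begin{equation}\label{eq:means}
\E\,w_t(V)\le w_0(V)\qquad\text{and}\qquad\E\,|S_t\setminus S_0|\le t\,w_0(V)\,.
\end{equation}
Moreover, there are events $B_\ell$, $B_{x,x'}$ and $B_x$, indexed by lines, by pairs of initially live points and by initially live points, each of probability at most $2me^{-1/\eta}$, such that the following hold for all $t\le\tau$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Outside $B_\ell$, we have $w_t(\ell)<\eta^6$.
\item Outside $B_{x,x'}$, if $x$ and $x'$ are live at time $t$ then $c_t(x,x')<\eta^4$.
\item Outside $B_x$, if $x$ is live at time $t$ and $1\le j\le m$ then
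\begin{equation}\label{eq:ej}
e_{j,t}(x)-e_{j,0}(x)-(j+1)\int_0^te_{j+1,s}(x)\,ds\le2\eta h\,.
\end{equation}
The left side of~\eqref{eq:ej} is also at least $-2\eta h$, unless before time $t$ some point was discarded while it belonged to a member of $\cE_j(x)$.
\end{enumerate}
\end{lemma}

We first compute the effect of a single selection on each statistic, and then apply a martingale inequality.

\subsection{The effect of one selection}
Throughout this subsection we fix a state in which every live point satisfies~\eqref{eq:limits} with weak inequalities. This is the situation just before any instant of the process. Sums over points run over live points.

The first lemma is the weighted form of the variance computation in~\cite[Lemma~3.4]{CJMS}.

\begin{lemma}\label{lem:variance}
For every $X\subseteq V$ we have
\[ \sum_yw(y)\,w(X\cap N(y))=\sum_{z\in X}w(z)d(z) \]
and
\[ \sum_yw(y)\,w(X\cap N(y))^2\le\eta^4w(X)^2+h\eta^8w(X)\,. \]
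\end{lemma}

\begin{proof}
The identity follows from the symmetry of $N$. For the same reason the second sum equals $\sum_{z,z'\in X}w(z)w(z')c(z,z')$. The terms with $z\ne z'$ have $c(z,z')\le\eta^4$, and the terms with $z=z'$ have $w(z)c(z,z)=w(z)d(z)\le h\eta^8$.
\end{proof}

Unlike in a fixed graph, a selection can also create common neighbours. The bound on line weights controls this.

\begin{lemma}\label{lem:codeg}
Let $x\ne x'$ be live and let $X=N(x)\cap N(x')$. There is a function $\gamma$ with $0\le\gamma\le2\eta^6$ and $\sum_yw(y)\gamma(y)\le3h\eta^6$ such that selecting any $y\notin N(x)\cup N(x')$ changes $c(x,x')$ by $\gamma(y)-w(X\cap N(y))$.
\end{lemma}

\begin{proof}
For $y\notin N(x)\cup N(x')$, let $\gamma(y)$ be the total weight of the points that join $X$ when $y$ is selected. For other $y$, put $\gamma(y)=0$. The points that leave $X$ are those of $X\cap N(y)$. Any new member of $N(x)$ lies on $\ell_{xy}\setminus\{x,y\}$, and similarly for $x'$, so $\gamma(y)\le w(\ell_{xy})+w(\ell_{x'y})\le2\eta^6$.

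A point $z$ can join $X$ in three ways. It may already be in $N(x')$ and now join $N(x)$, in which case $y\in\ell_{xz}$. Such pairs $(y,z)$ contribute at most
\[ \sum_{z\in N(x')\setminus\{x\}}w(z)\,w(\ell_{xz})\le h\eta^6 \]
to $\sum_yw(y)\gamma(y)$. The same holds with $x$ and $x'$ exchanged. Finally, $z$ may join both sets at once. Then $\ell_{xy}=\ell_{yz}=\ell_{x'y}$, so $y,z\in\ell_{xx'}$, and these pairs contribute at most $w(\ell_{xx'})^2\le\eta^{12}$.
\end{proof}

Between events, $e_j(x)$ grows at rate $\dot e_j(x)=\sum_{U\in\cE_j(x)}\pi(U)\sum_{u\in U}d(u)$. We next show that this growth almost exactly cancels the expected loss from selections.

\begin{lemma}\label{lem:deg}
Let $x$ be live and let $1\le j\le m$. There is a function $\xi$ such that selecting any $y\notin N(x)$ changes $e_j(x)$ by $\xi(y)$, and such that $|\xi|\le h\eta^4$, $\ \sum_yw(y)|\xi(y)|\le3mh^2$ and
\begin{equation}\label{eq:drift}
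\dot e_j(x)+\sum_yw(y)\xi(y)=(j+1)e_{j+1}(x)\pm m^2h\eta^4 .
\end{equation}
\end{lemma}

\begin{proof}
For $U\in\cE_j(x)$, let $\ell_U$ be the line containing $U\cup\{x\}$ and let
\[ R(U)=\Big(\ell_U\cup\bigcup_{u\in U}N(u)\Big)\setminus\{x\}\,. \]
We put $\xi=\gamma-\beta$, where
\[ \gamma(y)=\sum_{U'\in\cE_{j+1}(x):\,y\in U'}\pi(U'\setminus\{y\})\qquad\text{and}\qquad\beta(y)=\sum_{U\in\cE_j(x):\,y\in R(U)}\pi(U)\,. \]
Suppose that $y\notin N(x)$ is selected. A set $U$ leaves $\cE_j(x)$ exactly when one of its points becomes covered or its line receives $y$, that is, when $y\in R(U)$. The sets that enter $\cE_j(x)$ are the sets $U'\setminus\{y\}$ with $y\in U'\in\cE_{j+1}(x)$. The points of such a set do stay live, because their line contained at most $m-2$ points of $S$. Thus $e_j(x)$ changes by $\xi(y)$.

We have $\gamma(x)=\beta(x)=0$, so let $y\ne x$. Then $\gamma(y)\le w(\ell_{xy})^j\le\eta^6$. If $j=1$ and $U=\{u\}$, then all live points of $\ell_U$ lie in $N(u)$, and so $\beta(y)\le c(x,y)\le\eta^4$. Now let $j\ge2$. The members of $\cE_j(x)$ containing a given point $u$ all lie on $\ell_{xu}$, so they contribute at most $w(u)\eta^6$ to $\beta(y)$. The members lying on $\ell_{xy}$ contribute at most $\eta^6$. Hence $\beta(y)\le d(y)\eta^6+\eta^6\le h\eta^4$. In all cases $|\xi|\le h\eta^4$.

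Changing the order of summation gives
\[ \sum_yw(y)\gamma(y)=(j+1)e_{j+1}(x)\qquad\text{and}\qquad\sum_yw(y)\beta(y)=\sum_{U\in\cE_j(x)}\pi(U)\,w(R(U))\,. \]
By the union bound and the second Bonferroni inequality,
\[ \sum_{u\in U}d(u)-\binom j2\eta^4-\eta^8\le w(R(U))\le\sum_{u\in U}d(u)+\eta^6 . \]
Since $e_j(x)\le h$, this proves~\eqref{eq:drift}. It also gives $\sum_yw(y)|\xi(y)|\le mh+h(mh+1)\le3mh^2$.
\end{proof}

\subsection{Concentration and the proof of Lemma~\ref{lem:track}}
Let $\xi_s(y)$ be a bounded function of the point $y$ and of the state just before time $s$. Then
\[ M_t=\sum_{\substack{y\text{ selected at}\\ \text{a time }s\le t}}\xi_s(y)-\int_0^t\sum_yw_s(y)\xi_s(y)\,ds \]
is a martingale, which we call the \emph{martingale of $\xi$}. We use the following continuous-time form of Freedman's inequality~\cite{Freedman}. It requires only an upper bound on the jumps.

\begin{lemma}\label{lem:freedman}
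Let $b\ge0$ and $r,v>0$. If $\xi\le b$ and $\int_0^\tau\sum_yw_s(y)\xi_s(y)^2\,ds\le v$ almost surely, then
\[ \P\Big(\sup_{t\le\tau}M_t\ge r\Big)\le\exp\Big(-\frac{r^2}{2v+2br/3}\Big). \]
\end{lemma}

\begin{proof}
Put $\theta=r/(v+br/3)$ and $\phi(u)=e^u-1-u$. The process
\[ \exp\Big(\theta M_t-\int_0^t\sum_yw_s(y)\,\phi(\theta\xi_s(y))\,ds\Big) \]
is the exponential martingale of $\theta M$, and it has mean $1$. For $u\le\theta b<3$ we have $\phi(u)\le u^2/(2-2\theta b/3)$. The integral is therefore at most $\theta^2v/(2-2\theta b/3)=\theta r/2$. By the maximal inequality, the required probability is at most $e^{-\theta r/2}$.
\end{proof}

Each of our statistics $F$ changes smoothly between events, jumps by some amount $\xi(y)$ when $y$ is selected, and can only drop at a discard. If $M$ is the martingale of $\xi$, then
\begin{equation}\label{eq:decomp}
F_t=F_0+M_t+\int_0^t\Big(\dot F_s+\sum_yw_s(y)\xi_s(y)\Big)ds-Z_t\,,
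\end{equation}
where $Z_t\ge0$ is the total drop caused by discards before time $t$. When $F$ is attached to one or two points, we use~\eqref{eq:decomp} only while those points are live, and we set $\xi=0$ afterwards. In particular $\xi(y)$ need not be the true jump of $F$ if selecting $y$ would cover one of them.

\begin{proof}[Proof of Lemma~\ref{lem:track}]
Write $\Lambda=h\tau$. By~\eqref{eq:params} we have $\tau\le\Lambda$ and $1\le\Lambda\le1/(100m\eta)$.

First take $F=w(X)$ for a fixed set $X$, so that $\xi(y)=-w(X\cap N(y))$. By Lemma~\ref{lem:variance}, the integrand in~\eqref{eq:decomp} vanishes. The case $X=V$ gives the first part of~\eqref{eq:means}. The second part follows because selections occur at total rate $w_s(V)$.

For (i), take $X=\ell$ and let $B_\ell$ be the event $\sup_{t\le\tau}M_t\ge\eta^6/2$. By Lemma~\ref{lem:variance} we have $\sum_yw(y)\xi(y)^2\le\eta^{16}+h\eta^{14}\le2h\eta^{14}$. Lemma~\ref{lem:freedman}, with $b=0$ and $v=2\Lambda\eta^{14}$, gives
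\[ \P(B_\ell)\le\exp\Big(-\frac1{16\Lambda\eta^2}\Big)\le e^{-1/\eta}. \]
Outside $B_\ell$ we have $w_t(\ell)\le w_0(\ell)+M_t<\eta^6$.

For (ii), take $F=c(x,x')$ and $\xi(y)=\gamma(y)-w(X\cap N(y))$, with $X$ and $\gamma$ as in Lemma~\ref{lem:codeg}. By Lemma~\ref{lem:variance}, the integrand in~\eqref{eq:decomp} equals $\sum_yw(y)\gamma(y)$, so the integral is at most $3\Lambda\eta^6\le\eta^4/4$. Since $w(X)\le\eta^4$, the same two lemmas give
\[ \sum_yw(y)\xi(y)^2\le\sum_yw(y)\gamma(y)^2+\sum_yw(y)\,w(X\cap N(y))^2\le6h\eta^{12}+2h\eta^{12}. \]
Let $B_{x,x'}$ be the event $\sup_{t\le\tau}M_t\ge\eta^4/2$. Lemma~\ref{lem:freedman}, with $b=2\eta^6$ and $v=8\Lambda\eta^{12}$, gives
\[ \P(B_{x,x'})\le\exp\Big(-\frac{\eta^8/4}{16\Lambda\eta^{12}+2\eta^{10}/3}\Big)\le\exp\Big(-\frac1{4\eta^2}\Big)\le e^{-1/\eta}. \]
Outside $B_{x,x'}$ we have $c_t(x,x')<\eta^4/4+\eta^4/2+\eta^4/4$.

For (iii), take $F=e_j(x)$ with $\xi$ as in Lemma~\ref{lem:deg}. Then $\sum_yw(y)\xi(y)^2\le3mh^3\eta^4$. We apply Lemma~\ref{lem:freedman} to $\xi$ and to $-\xi$, with $b=h\eta^4$ and $v=3m\Lambda h^2\eta^4$, and obtain
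\[ \P\Big(\sup_{t\le\tau}|M_t|\ge\eta h\Big)\le2\exp\Big(-\frac1{7m\Lambda\eta^2}\Big)\le2e^{-1/\eta}. \]
Let $B_x$ be the union of these events over $1\le j\le m$. The error term in~\eqref{eq:drift} integrates to at most $m^2\Lambda\eta^4\le\eta h$. Both assertions of (iii) now follow from~\eqref{eq:decomp}, since $Z_t=0$ in the situation of the second.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}

We run the process twice. In the first run $\eta$ is small enough for a union bound over the whole space, and no point is discarded. At its end, each live point interacts with only polylogarithmically many others. In the second run we can therefore take $\eta$ much larger, since we need a union bound only over the surroundings of a single point.

Fix a linear space as in Theorem~\ref{thm:general}, with $D$ large, and put
\[ L=\log D,\qquad\rho=(m!\,D)^{-1/m},\qquad\eta_1=L^{-3},\qquad\eta_2=L^{-1/(10m)}. \]
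Define $T$, $h$ and $d_*$ by
\[ \rho\,e^{T^m/m!}=\frac{\eta_1^8}2,\qquad h=2T^{m-1},\qquad d_*=\frac{T^{m-1}}{(m-1)!}\,. \]
Then $T^m/m!=(1+o(1))L/m$, and so
\begin{equation}\label{eq:T}
T=\Theta(L^{1/m})\qquad\text{and}\qquad\rho T=(1+o(1))\Big(\frac L{mD}\Big)^{1/m}.
\end{equation}
We call a state \emph{balanced} if every point is either covered or live, and
\begin{gather*}
0.4\,\eta_1^8\le w(x)\le0.6\,\eta_1^8,\qquad d(x)=d_*\pm1,\qquad e_j(x)\le h/2+1,\\
w(\ell)\le\eta_1^6,\qquad c(x,x')\le\eta_1^4
\end{gather*}
for all distinct live $x,x'$, all lines $\ell$ and all $j$.

\subsection{Covering step}
The first run builds almost all of the arc.

\begin{lemma}\label{lem:cover}
There is a balanced state $(S,w)$ with $|S|+5\eta_2^{-8}w(V)\le(1+o(1))\,n\rho T$.
\end{lemma}

\begin{proof}
Start from $S=\emptyset$ and $w\equiv\rho$, and run the process with $\eta=\eta_1$ and $\tau=T$. Condition~\eqref{eq:params} holds because $h\tau=2T^m=\Theta(L)$. Initially $N(x)=\{x\}$, so all codegrees vanish, and $w(\ell)\le L^{-19}\le\eta^6/2$. Also $e_j(x)=0$ for $j<m$, while $e_m(x)=(1\pm L^{-3})/m!$. Hence every point is within limits and Lemma~\ref{lem:track} applies.

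There are at most $3n^2\le3e^{2L^2}$ events in that lemma, each of probability at most $2me^{-L^3}$. Let $G$ be the event that none of them occurs, so that $\P(G)=1-o(1)$. We claim that on $G$ no point is discarded and the final state is balanced.

Suppose that $G$ holds, that no point has been discarded before time $t$, and that $x$ is live at time $t$. The functions
\[ f_j(t)=\frac{t^{m-j}}{j!\,(m-j)!}\quad(1\le j\le m),\qquad f_{m+1}=0 \]
satisfy $f_j'=(j+1)f_{j+1}$. Let $\eps_j=\sup_{s\le t}|e_{j,s}(x)-f_j(s)|$. Both bounds of Lemma~\ref{lem:track}(iii) are available, and they give
\[ \eps_m\le3\eta h\qquad\text{and}\qquad\eps_j\le2\eta h+mT\eps_{j+1}\quad(j<m). \]
It follows that $\eps_j=O(\eta T^{2m-2})=o(1/T)$ for every $j$. Since $f_j\le h/2$ on $[0,T]$, we obtain $e_{j,t}(x)\le h/2+o(1)$. Since $w(x)\le\eta^8$, we also have $d_s(x)=f_1(s)+o(1/T)$ for all $s\le t$. By~\eqref{eq:weight},
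\[ w_t(x)=(1+o(1))\,\rho\,e^{t^m/m!}\le(1+o(1))\,\eta^8/2\,. \]
Together with parts (i) and (ii) of Lemma~\ref{lem:track}, these estimates show that $x$ is within limits at time $t$. So there is no first discard. At $t=T$ the same estimates show that the state is balanced, which proves the claim.

By~\eqref{eq:means},
\[ \E\big(|S_T|+5\eta_2^{-8}w_T(V)\big)\le n\rho\,\big(T+5L^{4/(5m)}\big)=(1+o(1))\,n\rho T\,. \]
The random variable on the left is non-negative, so conditioning on $G$ increases its mean by a factor of at most $1/\P(G)=1+o(1)$. Some outcome in $G$ therefore has the required property.
\end{proof}

\subsection{Completion step}
In a balanced state about $2\eta_1^{-8}w(V)$ points are uncovered, which is too many to handle arbitrarily. The second run replaces $\eta_1$ by $\eta_2$ in this count, while adding very few points.

\begin{lemma}\label{lem:complete}
If $(S,w)$ is balanced, then $S$ is contained in a complete $m$-arc of size at most $|S|+5\eta_2^{-8}w(V)$.
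\end{lemma}

\begin{proof}
Let $A$ be the set of live points and let $W=w(V)$. Every point of $A$ has weight at least $L^{-25}$, so $|A|\le L^{25}W$. Run the process from $(S,w)$ with $\eta=\eta_2$, with the same $h$ as before, and with $\tau$ defined by
\[ e^{d_*\tau}=(\eta_2/\eta_1)^8. \]
Then $h\tau=\Theta(\log L)$, so~\eqref{eq:params} holds and $\tau\le1$. The initial state is within limits and satisfies the hypotheses of Lemma~\ref{lem:track}. Since $h=\Theta(L^{1-1/m})$, for large $D$ we also have
\begin{equation}\label{eq:small}
2\le mh\tau\le\eta h\qquad\text{and}\qquad\eta h\tau=o(1)\,.
\end{equation}

We first identify the events that can affect a given point. Define a graph $\Gamma$ on $A$ by joining $x$ and $y$ if $\ell_{xy}$ contains at least $m+1$ points of $S\cup A$. Each neighbour of $x$ in $\Gamma$ belongs to a member of $\cE_j(x)$ in the initial state, for some $j$. Each such member $U$ has $\pi(U)\ge L^{-25m}$, and $e_j(x)\le h$. Hence $\Gamma$ has maximum degree at most $m^2hL^{25m}=L^{O(1)}$.

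The arc stays inside $S\cup A$ throughout the run. So if $y\in N(x)\setminus\{x\}$ at any time, then $xy$ is an edge of $\Gamma$. In particular, $c(x,x')$ can become positive only if $x$ and $x'$ are within distance $2$ in $\Gamma$. Weights never exceed $\eta^8$, so a line can reach weight $\eta^6$ only if it contains at least $\eta^{-2}\ge m+1$ points of $A$. If such a line passes through $x\in A$, then it equals $\ell_{xy}$ for some edge $xy$ of $\Gamma$.

Call $x\in A$ \emph{bad} if one of the following events occurs: $B_x$; or $B_{\ell_{xy}}$ for some edge $xy$ of $\Gamma$; or $B_{x,x'}$ for some $x'\ne x$ within distance $2$ of $x$. Call $x$ \emph{safe} if neither $x$ nor any of its neighbours in $\Gamma$ is bad. Then
\begin{equation}\label{eq:unsafe}
\P(x\text{ is not safe})\le L^{O(1)}\exp\big(-L^{1/(10m)}\big)\le L^{-25}.
\end{equation}

We claim that a point $x$ which is not bad is never discarded. By the previous two paragraphs and Lemma~\ref{lem:track}(i) and (ii), it never violates the limits on lines or codegrees. While it is live, \eqref{eq:ej} and~\eqref{eq:small} give
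\[ e_{j,t}(x)\le e_{j,0}(x)+mh\tau+2\eta h\le e_{j,0}(x)+3\eta h<h\,. \]
This bound is valid whether or not other points have been discarded. The case $j=1$ gives $d_t(x)\le d_*+4\eta h<h$. By~\eqref{eq:weight} and~\eqref{eq:small},
\[ w_t(x)\le0.6\,\eta_1^8\exp\big(d_*\tau+4\eta h\tau\big)=(0.6+o(1))\,\eta^8. \]
This proves the claim.

Now suppose that $x$ is safe. Then neither $x$ nor any of its neighbours in $\Gamma$ is ever discarded, so the lower bound in Lemma~\ref{lem:track}(iii) applies with $j=1$. While $x$ is live, it gives
\[ d_t(x)\ge e_{1,0}(x)-2\eta h\ge d_*-4\eta h\,. \]
Thus at time $\tau$ either $x$ is covered, or it is live and
\[ w_\tau(x)\ge0.4\,\eta_1^8\exp\big(d_*\tau-4\eta h\tau\big)\ge\eta^8/3\,. \]

Let $Y$ be the number of points not covered by $S_\tau$. All these points lie in $A$, and we have just shown that at most $3\eta^{-8}w_\tau(V)$ of them are safe. By~\eqref{eq:means} and~\eqref{eq:unsafe},
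\[ \E\big(|S_\tau\setminus S|+Y\big)\le\tau W+3\eta^{-8}W+L^{-25}|A|\le5\eta^{-8}W. \]
Choose an outcome in which $|S_\tau\setminus S|+Y$ is at most this value. Extending $S_\tau$ to a complete $m$-arc adds at most $Y$ further points.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:general}}
It remains to combine the two steps.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Lemma~\ref{lem:complete} to the balanced state given by Lemma~\ref{lem:cover}. We obtain a complete $m$-arc of size at most $(1+o(1))\,n\rho T$. By~\eqref{eq:T}, this is the required bound.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:sharp}}

We thin out a Steiner triple system at random, and show that no small set covers the resulting space.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Take a Steiner triple system on $n$ points, where $n\equiv1\pmod6$ is large. Keep each triple independently with probability $p=n^{-1/2}$, and make each pair that lies in no kept triple a line of size two. This gives a linear space. Put $D=p(n-1)/2$. By Chernoff's inequality, with probability $1-o(1)$ every point has $2$-degree $(1\pm(\log D)^{-3})D$. The other hypotheses of Theorem~\ref{thm:general} clearly hold.

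Let $s=\lfloor(1-\eps)n\sqrt{(\log D)/(2D)}\rfloor$ and fix a set $S$ of $s$ points. For $x\notin S$, let $r_x$ be the number of triples of the original system that consist of $x$ and two points of $S$. Then $\sum_xr_x\le s^2/2$. Call $x$ \emph{missed} if none of these $r_x$ triples is kept. Different points $x$ involve different triples, so they are missed independently. By convexity, the expected number $\mu$ of missed points satisfies
\[ \mu\ge(n-s)(1-p)^{s^2/(2(n-s))}=n\,D^{-(1-\eps)^2/2+o(1)}\ge n\,D^{-(1-\eps)/2}. \]
The probability that no point is missed is at most $e^{-\mu}$. There are at most $e^{s\log n}$ choices for $S$, and $s\log n=o(\mu)$. So with probability $1-o(1)$, every set of $s$ points misses some point outside it. A complete arc with at most $s$ points could be enlarged arbitrarily to a set of $s$ points that misses no point. Hence every complete arc has at least $s+1$ points.
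\end{proof}

\end{document}
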